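\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{innerthm}{Theorem}
\newenvironment{mythm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{warning}[theorem]{Warning}
\newtheorem*{conventions}{Conventions}
\numberwithin{equation}{subsection}

\newcommand{\bit}[1]{\textbf{\textit{#1}}}
\newcommand{\ot}{\otimes}
\newcommand{\TT}{\mathbb T}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}\newcommand{\Sph}{\mathbb S}
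\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\K}{\mathsf K}\newcommand{\sB}{\mathsf B}
\newcommand{\THH}{\mathsf{THH}}\newcommand{\TC}{\mathsf{TC}}
\newcommand{\TR}{\mathsf{TR}}
\newcommand{\Kt}{\K^{(2)}}\newcommand{\THHt}{\THH^{(2)}}
\newcommand{\TCt}{\TC^{(2)}}
\newcommand{\Mot}{\mathsf{Mot}}\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\Alg}{\mathsf{Alg}}\newcommand{\Mor}{\mathsf{Mor}}
\newcommand{\Cyc}{\mathsf{Cyc}}\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\SH}{\mathsf{SH}}\newcommand{\Fun}{\mathsf{Fun}}
\newcommand{\Map}{\mathsf{Map}}\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\Bord}{\mathsf{Bord}}\newcommand{\Tr}{\mathsf{Tr}}
\newcommand{\Lat}{\mathsf{Lat}}\newcommand{\id}{\mathsf{id}}
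\newcommand{\fib}{\mathsf{fib}}\newcommand{\trc}{\mathsf{trc}}
\newcommand{\ind}{\mathsf{ind}}\newcommand{\coind}{\mathsf{coind}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator*{\colim}{\mathsf{colim}}

\begin{document}

\title[The Taylor tower of secondary K-theory]{The secondary cyclotomic trace and\\ the Taylor tower of secondary K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a stable cyclotomic structure on twice-iterated topological Hochschild homology, indexed by isogenies of tori fibered over a circle.
Its invariants receive a trace from secondary $\K$-theory, by which we mean the continuous $\K$-theory of localizing motives.
We then compute every layer of the Taylor tower of secondary $\K$-theory, at every commutative ring spectrum, in terms of secondary topological Hochschild homology.
The first layer gives a secondary Dundas--McCarthy theorem.
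For connective rings, we deduce that the fiber of the secondary cyclotomic trace has constant Taylor tower modulo $p$, and we identify the limit of the Taylor tower of secondary $\K$-theory both $p$-adically and rationally.
The same results hold for $\cE_2$-algebras over a commutative base.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Ayala--Francis--Howard ask for a stable cyclotomic structure on $\THHt:=\THH\circ\THH$, and for a trace from secondary $\K$-theory to its invariants (Problem~1 of~\cite{AFH}).
The ordinary cyclotomic trace is useful because it is locally constant, and they expect a secondary one to lack this property.
We construct a secondary trace and show that it is constant to infinite order.

There are three main results, summarized here and stated precisely below.
Write $G:=\TT^2\rtimes\ZZ$, where $\ZZ$ acts by the shear $\left[\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right]$.

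\begin{itemize}
\item[] {\bf Theorem~\ref{X}.}
The $G$-action on $\THHt$ extends to a \bit{secondary cyclotomic structure}. There is a \bit{secondary cyclotomic trace} to its invariants,
\[
\trc\colon \Kt\longrightarrow \TCt~.
\]

\item[] {\bf Theorem~\ref{Y1}.}
The layers of the Taylor tower of \bit{secondary $\K$-theory}, at any algebra, are
\[
D_n\Kt~\simeq~\Sigma\bigl(D_n\THHt\bigr)_{hG}~.
\]
This holds integrally and needs no connectivity hypothesis.

\item[] {\bf Theorem~\ref{Y2}.}
At each connective algebra, the fiber of $\trc$ has constant Taylor tower modulo $p$.
On extensions with $1$-connective fiber, the limit of the Taylor tower of relative $\Kt$ is $p$-adically relative $\TCt$, and is rationally relative $\Sigma(\THHt)_{hG}$.
\end{itemize}

\begin{conventions}
\leavevmode
{\small
\begin{itemize}
\item
Categories are $\infty$-categories. A prime $p$ is fixed, and cyclotomic structures are $p$-typical.
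A spectrum is \bit{$c$-connective} if $\pi_i=0$ for $i<c$.
\item
A \bit{2-algebra} is an associative algebra in associative algebras, equivalently an $\cE_2$-algebra.
\item
Group actions on spectra are Borel actions unless called genuine.
\item
A functor is \bit{continuous} if it preserves colimits, and \bit{strongly continuous} if it has a continuous right adjoint.
Localizing invariants, such as nonconnective $\K$-theory and $\THH$, are extended to dualizable presentable stable categories as in~\cite{Ef1}.
\item
For a functor $F$ and a morphism $B\to A$, put $F(B,A):=\fib\bigl(F(B)\to F(A)\bigr)$.
We write $P^A_nF$ and $D^A_nF$ for the stages and layers of Goodwillie's Taylor tower of $F$ on objects over $A$ (see~\cite{Go} and \S6.1 of~\cite{HA}).
\end{itemize}
}
\end{conventions}

\subsection{Secondary K-theory and its trace}

For a commutative ring spectrum $k$, let $\Mot_k$ be the category of localizing motives of $k$-linear categories.
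Taking the motive of an algebra is a symmetric monoidal functor $U\colon\Alg(\Mod_k)\to\Mot_k$, so it carries 2-algebras to associative algebras.
Efimov has proved that $\Mot_k$ is rigid, and in particular dualizable~\cite{Ef2}.
Therefore the whole category of motives has a $\K$-theory.

\begin{definition}
The \bit{secondary $\K$-theory} of a 2-algebra $A$ over $k$ is
\[
\Kt(A/k)~:=~\K\bigl(\Mod_{UA}(\Mot_k)\bigr)~.
\]
The secondary $\K$-theory of a commutative ring spectrum $A$ is $\Kt(A):=\Kt(A/A)=\K(\Mot_A)$.
\end{definition}

The free module $UA$ is compact with endomorphism ring $\K(A)$, which gives a map $\K(\K(A))\to\Kt(A/k)$.
Smooth and proper categories have compact motives, so the secondary $\K$-theories of To\"en--Vezzosi~\cite{TV} and Hoyois--Scherotzke--Sibilla~\cite{HSS} also map to $\Kt(A)$.

The group $G$ is the group of framed symmetries of the projection $\TT^2\to\TT$ (\S1.5 of~\cite{AFH}).
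Informally, a secondary cyclotomic spectrum assigns a spectrum $Z(E)$ to each torus $E$ fibered over a circle.
For each finite $p$-subgroup $C\subset E$, it refines the action of $C$ on $Z(E)$ to a genuine one, and identifies $\Phi^CZ(E)\simeq Z(E/C)$.
Definition~\ref{d.cyc} supplies the coherences.

\begin{mythm}{X}\label{X}
There is a stable presentably symmetric monoidal category $\Cyc_2$ of secondary cyclotomic spectra, with a conservative continuous symmetric monoidal functor to $G$-spectra, for which the following hold.
\begin{enumerate}
\item
The functor $\THHt$, from 2-algebras in spectra to $G$-spectra, lifts to $\Cyc_2$.
\item
Put $\TCt(A):=\hom_{\Cyc_2}\bigl(\one,\THHt(A)\bigr)$. There is a map
\[
\trc\colon\Kt(A/k)\longrightarrow\TCt(A)~,
\]
natural in $k$ and in the 2-algebra $A$ over $k$.
The resulting map $\K(\K(A))\to\THHt(A)^{h\TT^2}$ is the iterated Dennis trace.
\end{enumerate}
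\end{mythm}

\subsection{The Taylor tower}

\begin{notation}\label{n.cases}
The pair $(\cA,\Kt)$ stands for either of the following.
\begin{enumerate}
\item[(i)] The category of commutative ring spectra, with the functor $A\mapsto\Kt(A)$.
\item[(ii)] The category of 2-algebras over a fixed $k$, with the functor $A\mapsto\Kt(A/k)$.
\end{enumerate}
In case~(ii), statements about connective algebras assume that $k$ is connective.
\end{notation}

\begin{mythm}{Y.1}\label{Y1}
For every $A\in\cA$ and $n\geq1$, the trace induces an equivalence between functors on $\cA_{/A}$:
\[
D^A_n\Kt~\simeq~\Sigma\bigl(D_n^A\THHt\bigr)_{hG}~.
\]
\end{mythm}

Dundas--McCarthy identified stable $\K$-theory with topological Hochschild homology~\cite{DM}.
The case $n=1$ gives the secondary form of their theorem.

\begin{cor}\label{c.stable}
For a commutative ring spectrum $A$ and an $A$-module $M$, there is a natural equivalence
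\[
\colim_m\Omega^m\Kt(A\oplus\Sigma^mM,A)~\simeq~\Sigma\bigl(\THHt(A)\ot_AM\bigr)_{h\ZZ}~,
\]
where $\ZZ$ acts by the shear.
For $A=\Sph$, this spectrum is $\Sigma M\oplus\Sigma^2M$.
\end{cor}

\begin{example}
Take $k=A=\Sph$ in case~(ii), and let $B$ be the free 2-algebra on a spectrum $V$.
The factorization homology of a free algebra is given by configuration spaces~\cite{AF}, so
\[
D^{\Sph}_n\Kt(B)~\simeq~\Sigma\Bigl(\bigl(\mathsf{Conf}_n(\TT^2)_{hG}\bigr)_+\wedge V^{\ot n}\Bigr)_{h\Sigma_n}~.
\]
Here $\mathsf{Conf}_n(\TT^2)_{hG}$ is the moduli space of $n$-pointed genus one curves near the cusp: the cover of $\mathcal M_{1,n}$ belonging to the shear subgroup of $\mathsf{SL}_2(\ZZ)$.
It takes the place held in primary $\K$-theory by the set of cyclic orderings of $n$ points.
\end{example}

Denote the limit of the relative Taylor tower by
\[
\widehat{\K}^{(2)}(B,A)~:=~\lim_n\bigl(P^A_n\Kt\bigr)(B,A)~.
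\]
The next result is a secondary form, at the level of Taylor towers, of the theorems of McCarthy~\cite{Mc} and Goodwillie~\cite{Go86} (see also~\cite{DGM}).

\begin{mythm}{Y.2}\label{Y2}
Let $B\to A$ be a morphism between connective objects of $\cA$.
\begin{enumerate}
\item
For every $n$, the trace induces an equivalence
\[
\bigl(P_n^A\Kt\bigr)(B,A)/p\xrightarrow{~\simeq~}\bigl(P^A_n\TCt\bigr)(B,A)/p~.
\]
\item
If the fiber of $B\to A$ is $1$-connective, then the trace induces equivalences
\[
\widehat{\K}^{(2)}(B,A)^\wedge_p~\simeq~\TCt(B,A)^\wedge_p
\qquad\text{and}\qquad
\widehat{\K}^{(2)}(B,A)\ot\QQ~\simeq~\Sigma\,\THHt(B,A)_{hG}\ot\QQ~.
\]
\end{enumerate}
\end{mythm}

The idea of the proof is as follows.
Regard $\THH$ as a fiber functor on motives.
Its only symmetries are the rotations of the circle (Corollary~\ref{c.galois}), and the derivative of $U$ is pushed forward from this fiber functor (Lemma~\ref{l.N}).
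The derivative of the $\K$-theory of motives is therefore an integral over loops in $\sB\TT$, and such loops are tori fibered over a circle.

\subsection{Remarks on scope and on earlier work}

\begin{warning}
We do not prove that $\Kt(B,A)\to\widehat{\K}^{(2)}(B,A)$ is an equivalence.
By Theorem~\ref{Y2}(2), for extensions with $1$-connective fiber, this convergence modulo $p$ is equivalent to the trace square being $p$-adically cartesian.
Our proofs use all localizing motives, and we assert nothing about the Taylor towers of the secondary $\K$-theories of~\cite{TV} or~\cite{HSS}, nor of those built from additive motives in~\cite{MGS} and~\cite{Mat}.
We also do not compare $\TCt$ with $\TC\circ\TC$.
\end{warning}

\begin{remark}
Problem~1 of~\cite{AFH} is posed for the larger group $\TT^2\rtimes\mathsf{Braid}_3$.
For our $\Kt$, no natural trace extending ours has that symmetry.
Indeed, take $A=M=\QQ[x]$ in Corollary~\ref{c.stable}.
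The $\TT^2$-invariants of the derivative of $\THHt$ are $\Sigma^2\THHt(A)$.
By Proposition~\ref{p.first}, the derivative of the trace hits every shear-invariant class in its homotopy.
But $\pi_1\THHt(A)=A\ot\mathsf H_1(\TT^2)$ has nonzero shear-invariants, and no nonzero $\mathsf{SL}_2(\ZZ)$-invariants.
\end{remark}

\begin{remark}
The reason given in \S0.4 of~\cite{AFH} for doubting local constancy is that configuration spaces of the torus are not orbits of its symmetry group, so that Hesselholt's calculation~\cite{He} has no evident analogue.
Our argument needs only configurations of one point, because it varies the algebra at which derivatives are taken.
\end{remark}

\begin{remark}
The secondary Chern character to $\TT^2$-invariants is due to~\cite{TV} and~\cite{HSS}.
For commutative rings, isogenies act on genuine fixed points of $\THHt$ in the covering homology of Brun--Carlsson--Dundas~\cite{BCD} and Carlsson--Douglas--Dundas~\cite{CDD}.
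Our organization of cyclotomic structures by a category of coverings follows the spirit of~\cite{AMR}, and our use of Bachmann--Hoyois' norms to control coherences follows~\cite{Yu}.
The closest precedent for \S\ref{s.galois} is Ramzi's computation of the endomorphisms of $\THH$~\cite{Ram}; the idea of applying the Dundas--McCarthy theorem for that purpose is his.
The passage from first derivatives at all points to higher derivatives goes back to Goodwillie, and is central to Raskin's account~\cite{Ras}.
\end{remark}

\section{The secondary cyclotomic trace}

\subsection{Motives}\label{s.mot}

Let $\cE$ be a rigid presentably symmetric monoidal stable category, and write $\Gamma:=\hom(\one,-)$.
We use the following known results.

\begin{enumerate}
\item[(M1)]
The unit of $\cE$ is compact, and $\Gamma(-\ot-)$ exhibits $\cE$ as self-dual.
A continuous symmetric monoidal functor between rigid categories has a continuous right adjoint, which satisfies the projection formula (Chapter~1, \S9 of~\cite{GR}; see also~\cite{Ef2}).

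\item[(M2)]
There is a universal localizing invariant $U$ of dualizable $\cE$-modules that is \bit{finitary}, meaning that it preserves filtered colimits.
It is also universal as a symmetric monoidal invariant, and its target $\Mot(\cE)$ is rigid~\cite{Ef2}.
One obtains the same target from the \bit{relatively compactly generated} modules, which are those generated over $\cE$ by compact objects.
By definition, $\Mot_k=\Mot(\Mod_k)$.

\item[(M3)]
Extension and restriction of scalars along $\cE\to\cE'$ preserve exact sequences and filtered colimits of dualizable modules.
They therefore descend to an adjunction between categories of motives.
Applying this to $\Sp\to\cE$ and using~\cite{BGT} and~\cite{Ef1}, one has $\Gamma\,U(\cC)\simeq\K(\cC)$.
\end{enumerate}

For an algebra $R$ in $\cE$, we abbreviate $UR:=U(\Mod_R(\cE))$.
The \bit{Dennis trace} $\K(\cC)\to\THH(\cC)^{h\TT}$ applies $\THH$ to a morphism $\one\to U(\cC)$, then restricts along the unit $\Sph\to\THH(\cE)$.

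\begin{lemma}\label{l.ff}
For a morphism $A\to B$ of commutative ring spectra, extension of scalars induces a fully faithful, strongly continuous functor $\Mod_{UB}(\Mot_A)\to\Mot_B$.
\end{lemma}

\begin{proof}
By~(M3), its right adjoint is induced by restriction of scalars, and so is continuous.
Restriction after extension is $UB\ot-$, so the unit of the adjunction is an equivalence on free modules.
These generate under colimits.
\end{proof}

\subsection{Traces along circles}

Let $\mathbf S$ be the category whose objects are spaces and whose morphisms from $Y$ to $Y''$ are spans $Y\leftarrow Y'\to Y''$ in which the first leg is a finite covering.
The functor corepresented by a point is the free commutative monoid $\Sym(Y)$, and it embeds $\mathbf S$ fully faithfully in commutative monoids.
So, for $\cV$ symmetric monoidal, the category
\[
\Fun(Y,\cV)~\simeq~\Fun^{\ot}\bigl(\Sym(Y),\cV\bigr)
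\]
is contravariant in $Y\in\mathbf S$.
A span acts by restricting along its second leg, then tensoring along the fibers of its first.

Let $\Bord(Y)$ be the category of oriented $1$-dimensional bordisms with a map to $Y$.
It is covariant in $Y\in\mathbf S$: a span pulls a bordism back along its first leg, and composes with its second.
The $1$-dimensional cobordism hypothesis states that the inclusion of positive points $\Sym(Y)\to\Bord(Y)$ freely adjoins duals (see~\cite{Lu}, \cite{Har}, and \S3 of~\cite{St}).
The endomorphisms of the unit in $\Bord(Y)$ form the commutative monoid $\Sym(\cL Y)$, where
\[
\cL Y~:=~\Map(\TT,Y)_{h\TT}
\]
is the space of oriented circles over $Y$.
In this way $\cL$ is an endofunctor of $\mathbf S$.

For a symmetric monoidal $(\infty,2)$-category $\mathbf C$, let $\mathbf C^{\sf d}$ be the category of dualizable objects and those $1$-morphisms that have right adjoints.
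Let $\Omega\mathbf C$ be the category of endomorphisms of the unit.

\begin{lemma}\label{l.int}
There is a symmetric monoidal functor
\[
\textstyle\int\colon\Fun(Y,\mathbf C^{\sf d})\longrightarrow\Fun(\cL Y,\Omega\mathbf C)~,
\]
natural in $Y\in\mathbf S$ and in $\mathbf C$.
Its restriction to $\Map(\TT,Y)$ takes the trace of the monodromy.
\end{lemma}

\begin{proof}
This is the construction of \S2 of~\cite{HSS}, carried out over $Y$.
A map from $Y$ to the space of dualizable objects extends uniquely over $\Bord(Y)$; restrict the extension to closed manifolds.
This defines $\int$ on spaces of objects, naturally in $Y$ and $\mathbf C$.
Now apply this to the symmetric monoidal category of functors $[m]\to\mathbf C$ and oplax transformations.
By \S2 of~\cite{HSS}, its dualizable objects are the functors $[m]\to\mathbf C^{\sf d}$, and the endomorphisms of its unit are the functors $[m]\to\Omega\mathbf C$.
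Letting $[m]$ vary gives the functor $\int$.
Naturality in $Y$ makes it symmetric monoidal.
\end{proof}

Suppose $\cV$ is symmetric monoidal with sifted colimits, over which $\ot$ distributes.
Its algebras and bimodules form a symmetric monoidal $(\infty,2)$-category $\mathbf C$, in which every object is dualizable and $\Omega\mathbf C\simeq\cV$.
This is functorial for symmetric monoidal functors that preserve sifted colimits~\cite{Hau}.
Put $\Mor(\cV):=\mathbf C^{\sf d}$.
Since $\Mor$ preserves finite products, it is enriched over commutative monoids.
This gives the first arrow in the following composite, which is natural in $Y\in\mathbf S$ and in $\cV$:
\begin{equation}\label{e.mor}
\Mor\bigl(\Fun(Y,\cV)\bigr)\longrightarrow\Fun\bigl(Y,\Mor(\cV)\bigr)\xrightarrow{~\int~}\Fun(\cL Y,\cV)~.
\end{equation}
For $Y=\ast$, it is Hochschild homology with its circle action.

\begin{observation}\label{o.tori}
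A point of $\cL^2Y$ is a \bit{fibered torus} $E$, meaning an oriented circle bundle over an oriented circle, together with a map $E\to Y$.
In particular,
\[
\cL(\ast)\simeq\sB\TT~,\qquad\cL^2(\ast)\simeq\sB G~,\qquad\Map(\TT,\sB\TT)\simeq\sB H~,
\]
where $H\cong\TT\times\ZZ$ is the kernel of the action $G\to\TT$ on the base circle.
A finite covering of $Y$ acts on $\Sym(\cL^2Y)$ by pulling back $E$.
The pullback is fibered by the components of the preimages of the fibers of $E$.
\end{observation}

\subsection{Cyclotomic structures}

Let $\mathbf F\subset\mathbf S$ be the full subcategory of finite groupoids whose automorphism groups are $p$-groups.
By \S9 of~\cite{BH}, there is a finite-product-preserving functor $\SH$ from $\mathbf F$ to symmetric monoidal categories with sifted colimits, for which $\SH(\sB Q)$ is the category of genuine $Q$-spectra.
The first leg of a span acts by restriction.
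The second leg acts by the Hill--Hopkins--Ravenel norm for an injection of groups, and by geometric fixed points for a surjection.

\begin{definition}\label{d.cyc}
For $n=0,1,2$, define the symmetric monoidal category $\Cyc_n$ as the end
\[
\Cyc_n~:=~\int_{X\in\mathbf F}\Fun\bigl(\cL^nX,\SH(X)\bigr)~.
\]
A \bit{secondary cyclotomic spectrum} is an object $Z\in\Cyc_2$, and $\TCt(Z):=\hom(\one,Z)$.
\end{definition}

Consider the category of elements of the functor $X\mapsto\Sym(\cL^nX)$ on $\mathbf F$.
An object is a map $E\to X$, where $E$ is a finite disjoint union of points, of oriented circles, or of fibered tori, for $n=0,1,2$ respectively.
A morphism from $(E_1\to X_1)$ to $(E_2\to X_2)$ is a span $X_1\leftarrow X'\to X_2$ with an identification $E_1\times_{X_1}X'\simeq E_2$ over $X_2$.
Let $\cK_n$ be the full subcategory in which $E$ and $X$ are connected and $\pi_1E\to\pi_1X$ is surjective.

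\begin{lemma}\label{l.cyc}
Restriction gives an equivalence $\Cyc_n\simeq\lim_{(E\to X)\in\cK_n}\SH(X)$.
Consequently $\Cyc_n$ is stable and presentably symmetric monoidal, and $\Cyc_0\simeq\Sp$.
The functor $\Cyc_n\to\Fun(\cL^n(\ast),\Sp)$ is continuous and conservative.
\end{lemma}

\begin{proof}
The category $\mathbf F$ is semiadditive, so natural transformations between product-preserving functors on it are automatically symmetric monoidal.
Hence $\Cyc_n$ is the limit of $\SH$ over the whole category of elements.

Let $\cK'$ be the full subcategory of those $E\to X$ with connected fibers.
Every $E\to X$ factors uniquely as a map $E\to X_E$ with connected fibers followed by a finite covering.
Having connected fibers is stable under pullback, so $(E\to X)\mapsto(E\to X_E)$ is right adjoint to the inclusion of $\cK'$.
Thus the limit can be computed over $\cK'$.
A morphism from $(E\to X)\in\cK'$ to an object of $\cK_n$ factors uniquely through restriction to a component of $X$.
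Since $\SH(X)$ is the product over these components, $\SH_{|\cK'}$ is right Kan extended from $\cK_n$.
This proves the first assertion.

Along a morphism in $\cK_n$, the functor $\SH$ is a restriction followed by geometric fixed points, so it is continuous and symmetric monoidal.
It remains to see conservativity.
For $Z\in\Cyc_n$, each geometric fixed point spectrum of $Z(E\to X)$ is $Z(E'\to\ast)$ for a connected cover $E'$ of $E$, and geometric fixed points detect equivalences.
\end{proof}

Apply~(\ref{e.mor}) with $Y=\cL^nX$ and $\cV=\SH(X')$, and pass to ends.
The result is a symmetric monoidal functor
\begin{equation}\label{e.thh}
\THH\colon\Mor(\Cyc_n)\longrightarrow\Cyc_{n+1}\qquad(n=0,1)~,
\end{equation}
which on underlying spectra is topological Hochschild homology.

\begin{lemma}\label{l.plus}
Let $n\leq1$, let $\cE$ be rigid, let $O$ be a commutative algebra in $\Cyc_n$, and let $\tau\colon\cE\to\Mod_O(\Cyc_n)$ be continuous and symmetric monoidal.
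There is a continuous symmetric monoidal functor
\[
\tau^+\colon\Mot(\cE)\longrightarrow\Mod_{\THH(O)}(\Cyc_{n+1})~,\qquad UR\longmapsto\THH(\tau R)~,
\]
natural in $(\cE,O,\tau)$.
\end{lemma}

\begin{proof}
Consider the composite
\[
\Mor(\cE)\xrightarrow{~\tau~}\Mor\bigl(\Mod_O(\Cyc_n)\bigr)\xrightarrow{\rm forget}\Mor(\Cyc_n)\xrightarrow{(\ref{e.thh})}\Cyc_{n+1}~.
\]
The middle functor is right adjoint to extension of scalars, so it is lax symmetric monoidal.
The composite therefore lifts to $\THH(O)$-modules.
The lift is symmetric monoidal, because $\THH$ of ring spectra preserves tensor products and geometric realizations, and because of the conservativity in Lemma~\ref{l.cyc}.

The category $\Mor(\cE)$ consists of the $\cE$-modules generated by one compact object.
Left Kan extend the lift to all relatively compactly generated modules $\cC$.
The extension is the colimit over the filtered poset of singly generated full submodules of $\cC$, since taking the submodule generated by an image shows this poset to be cofinal.
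So the extension is symmetric monoidal, and its underlying spectrum is $\THH\bigl(\cC\ot_\cE\Mod_O(\Sp)\bigr)$.
This is a finitary localizing invariant of $\cC$.
By Lemma~\ref{l.cyc} so is the extension itself, and~(M2) gives $\tau^+$.

Each of these two extensions is unique, so $\tau^+$ inherits the naturality of its restriction to $\Mor(\cE)$.
\end{proof}

\subsection{Proof of Theorem~\ref{X}}\label{s.X}

Lemma~\ref{l.cyc} gives the stated properties of $\Cyc_2$.
For $A$ a 2-algebra, (\ref{e.thh}) makes $\THH(A)$ an algebra in $\Cyc_1$, and then makes $\THHt(A)$ an object of $\Cyc_2$.
Its underlying spectrum at a fibered torus $E$ is the Hochschild homology of $\THH(A)$ twisted by the monodromy of $E$.
This is how the Connes operators and the first shear are defined in \S0.2 of~\cite{AFH}; by the pushforward formula of~\cite{AF}, it is the factorization homology of $A$ over $E$.
This proves~(1).

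Apply Lemma~\ref{l.plus} twice, starting from the identity functor of $\Mod_k$.
The result is a functor
\begin{equation}\label{e.real}
\Mot(\Mot_k)\longrightarrow\Mod_{\THHt(k)}(\Cyc_2)~,\qquad UUA\longmapsto\THHt(A)~.
\end{equation}
By~(M3), its effect on morphisms out of the unit is a natural map $\trc\colon\Kt(A/k)\to\TCt(A)$.

We next describe the underlying map to $G$-invariants.
The circle acts on $\cD:=\Mod_{\THH(k)}(\Sp)$, and the first application of Lemma~\ref{l.plus} gives a $\TT$-invariant symmetric monoidal functor
\[
t\colon\Mot_k\longrightarrow\cD~,\qquad UR\longmapsto\THH(R)~.
\]
By~(M1), it has a continuous $\Mot_k$-linear right adjoint $r$.
So, for a dualizable $\Mot_k$-module $\cC$, the functor $\cC\to\cC\ot_{\Mot_k}\cD$ is a strongly continuous morphism between local systems of dualizable categories on $\sB\TT$, and its source is constant.
Lemma~\ref{l.int} turns it into a morphism of $G$-spectra
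\[
\chi\colon\THH(\cC)\longrightarrow\THH(\cC\ot_{\Mot_k}\cD)~,
\]
where $G$ acts on the source through $G/H=\TT$.
This is a unit-preserving transformation between finitary localizing invariants of $\cC$, and its target is the $G$-spectrum underlying~(\ref{e.real}).
Evaluating it on morphisms out of the unit motive gives the following.

\begin{observation}\label{o.borel}
For $\cC=\Mod_{UA}(\Mot_k)$, this square naturally commutes:
\[
\xymatrix{
\Kt(A/k)\ar[rr]^-{\trc}\ar[d]_-{\rm Dennis}&&\TCt(A)\ar[d]\\
\THH(\cC)^{h\TT}\ar[rr]^-{\chi}&&\THHt(A)^{hG}.
}
\]
\end{observation}

The composite $\Mod_{\K(A)}\to\cC\to\Mod_{\THH(A)}$ is extension of scalars along the $\TT$-invariant Dennis trace.
So Observation~\ref{o.borel} implies the last assertion of~(2).
\qed

\subsection{Two properties of secondary TC}

Let $\cW$ be the category of fibered tori and coverings of $p$-power degree.
It has one object up to equivalence. The endomorphism monoid is $\TT^2\rtimes\mathsf M$, where $\mathsf M$ consists of the upper triangular integer matrices whose diagonal entries are powers of $p$.
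In particular $\cW^{\simeq}\simeq\sB G$.

\begin{prop}\label{p.TC}
Let $Z\in\Cyc_2$.
\begin{enumerate}
\item
If the underlying $\TT^2$-spectrum of $Z$ has the form $\TT^2_+\wedge V$, then $\TCt(Z)\to Z^{hG}$ is an equivalence.
\item
If the underlying spectrum of $Z$ is $c$-connective, then $\TCt(Z)/p$ is $(c-4)$-connective.
\end{enumerate}
\end{prop}

\begin{proof}
An object of $\cK_2$ is a pair $(E,\Lambda')$, where $\Lambda'\subset\Lambda:=\pi_1E$ has $p$-power index.
A morphism $(E_1,\Lambda_1')\to(E_2,\Lambda'_2)$ is a covering $E_2\to E_1$ for which $\Lambda_1'\subset\Lambda_2'$.
The projection $\cK_2\to\cW^{\sf op}$ is a Cartesian fibration, whose Cartesian morphisms are those with $\Lambda'_1=\Lambda'_2$.
So Lemma~\ref{l.cyc} gives
\[
\TCt(Z)\simeq\lim_{E\in\cW^{\sf op}}\TR(E)~,\qquad\text{where}\qquad
\TR(E):=\lim_{\Lambda'}Z(E,\Lambda')^{\Lambda/\Lambda'}~.
\]
The last term is a spectrum of genuine fixed points, and the limit may be taken along the sequence $\Lambda'=p^m\Lambda$.

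Write $E''\to E$ for the cover belonging to $\Lambda''\subset\Lambda$.
Taking geometric fixed points defines a map
\begin{equation}\label{e.ghost}
Z(E,\Lambda')^{\Lambda/\Lambda'}\longrightarrow\prod_{\Lambda'\subset\Lambda''\subset\Lambda}Z(E'')^{h\Lambda/\Lambda''}~.
\end{equation}
Filter the genuine spectrum $Z(E,\Lambda')$ by families of subgroups, adding one subgroup at a time.
This is a finite filtration, and on its graded pieces~(\ref{e.ghost}) becomes the norm maps
\[
Z(E'')_{h\Lambda/\Lambda''}\longrightarrow Z(E'')^{h\Lambda/\Lambda''}~.
\]

In case~(1) these norms are equivalences, because a torus is a finite free complex for each of its finite subgroups.
Therefore $\TR(E)\simeq\prod_{\Lambda''}Z(E'')^{h\Lambda/\Lambda''}$.
This says that the projection $\TR(E)\to Z(E)$ exhibits $\TR$ as the right Kan extension of $Z$ along $\cW^\simeq\to\cW^{\sf op}$.
Taking limits proves~(1).

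In case~(2), the filtration shows that each $Z(E,\Lambda')^{\Lambda/\Lambda'}$ is $c$-connective.
So $\TR(E)/p$ is $(c-1)$-connective, and Lemma~\ref{l.cd} applies.
\end{proof}

\section{Derivatives of secondary K-theory}

\begin{conventions}
Let $\cX$ be a pointed category with finite colimits.
For a functor $F$ from $\cX$ to a presentable stable category, its \bit{derivative} is
\[
\partial F(x)~:=~\colim_m\Omega^m\,\fib\bigl(F(\Sigma^mx)\to F(0)\bigr)~.
\]
A \bit{family} of algebras is a functor $B$ from such an $\cX$ to a category of algebras.
Each $B(x)$ is then augmented over $A:=B(0)$.
We write $\partial F(B)$ for the derivative of $F\circ B$, and suppress $x$.
\end{conventions}

\subsection{The primary derivative}

Consider pairs $(\cC,f)$ of a dualizable category and a continuous endofunctor.
A morphism $(\cC,f)\to(\cC',h)$ is a strongly continuous functor $\phi$ with a transformation $\phi f\to h\phi$.
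By \S2 of~\cite{HSS}, it induces the map between categorical traces
\begin{equation}\label{e.tr}
\Tr(f)\longrightarrow\Tr(\phi^Rh\phi)\simeq\Tr(h\phi\phi^R)\longrightarrow\Tr(h)~,
\end{equation}
where $\phi^R$ is the right adjoint.
Let $\cC\oplus f$ be the category of modules for the square-zero monad $\id\oplus f$.
For a finitary localizing invariant $F$, let $F'(\cC,f)$ be the derivative of $f\mapsto F(\cC\oplus f)$.
The free functor is a morphism $(\cC,f)\to(\cC\oplus f,\id)$, so it induces a natural map $\Tr(f)\to\THH'(\cC,f)$.

We need the Dundas--McCarthy theorem in the following form.

\begin{lemma}\label{l.DM}
For every pair $(\cC,f)$, both of these maps are equivalences:
\[
{\rm(a)}\quad\TT_+\wedge\Tr(f)\longrightarrow\THH'(\cC,f)~,\qquad\qquad
{\rm(b)}\quad\K'(\cC,f)\xrightarrow{\rm Dennis}\THH'(\cC,f)^{h\TT}~.
\]
\end{lemma}

\begin{proof}
Choose a fully faithful, strongly continuous functor $j\colon\cC\to\cC'$ with $\cC'$ compactly generated~\cite{Ef1}, and put $h:=jfj^R$.
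Then $\cC\oplus f\to\cC'\oplus h$ is fully faithful.
Its right orthogonal consists of the modules whose underlying object lies in $\ker(j^R)$.
Since $h$ vanishes there, the quotient is $\cC'/\cC$, independently of $f$.
So $F'(\cC,f)\simeq F'(\cC',h)$.
Also $\Tr(f)\simeq\Tr(h)$, by~(\ref{e.tr}).
We may therefore assume that $\cC$ is compactly generated.

The cyclic bar construction of $\cC^\omega\oplus f$ splits according to the number $w$ of factors of $f$.
For $w\geq2$, its terms are diagonals of multilinear functors, so they have zero derivative.
The summand $w=1$ is the free cyclic object on the simplicial object that computes $\Tr(f)$.
This proves~(a), and identifies the target of~(b) with $\Sigma\Tr(f)$.

The compact objects of $\cC\oplus f$ embed fully faithfully in the category of twisted endomorphisms $a\to\Sigma f(a)$, $a\in\cC^\omega$ (\S3 of~\cite{Ras}).
The embedding is an equivalence for $f=0$, so by Lemma~\ref{l.quot} it induces an equivalence on derivatives of $\K$-theory.
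The main theorem of~\cite{HNS} identifies the derivative of the connective $\K$-theory of these twisted endomorphisms with $\Tr(\Sigma f)$, naturally in the pair.
Coconnective functors have zero derivative, so the same holds for nonconnective $\K$-theory.

Thus~(b) is a natural endomorphism of the functor $(\cC,f)\mapsto\Sigma\Tr(f)$.
This functor is continuous in $f$, so it suffices to treat $f=\hom(a,-)\ot b$ with $a,b$ compact.
The functor $\Sph\mapsto a$ and the map $\hom(a,b)\ot a\to b\to f(a)$ form a morphism
\[
\bigl(\Sp,\hom(a,b)\ot-\bigr)\longrightarrow(\cC,f)~,
\]
which induces the identity of $\hom(a,b)$ on traces.
This reduces us to $\cC=\Sp$, and then by continuity to $f=\id$.
Now~(b) is an endomorphism of $\Sigma\Sph$.
The Dennis trace of the unit $1+\epsilon$ has linear term $d\epsilon$, which has degree one on the top cell of $\TT_+$.
So~(b) is surjective on $\pi_1$, hence an equivalence.
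\end{proof}

\subsection{The derivative of the universal motive}\label{s.galois}

Fix $k$, and recall the adjunction $t\colon\Mot_k\rightleftarrows\cD\colon r$ from \S\ref{s.X}.

If $\TT$ acts on a stable category, then the forgetful functor from its invariant objects has a left adjoint $\ind$ and a right adjoint $\coind$.
The underlying object of $\coind\,Y$ is the finite limit $\lim_{\theta\in\TT}\theta Y$.
Atiyah duality for the circle gives $\ind\,Y\simeq\coind\,\Sigma Y$.

Let $B$ be a family of 2-algebras over $k$.
By Lemma~\ref{l.chain}, the motive
\[
N~:=~\partial U(B)
\]
is a $UA$-bimodule.
So $tN\simeq\partial\THH(B)$ is a $\TT$-invariant $\THH(A)$-bimodule in $\cD$.
Hochschild homology with coefficients is symmetric monoidal in the pair of an algebra and a bimodule.
Hence $\THH(A;B)\to\THH(B)$ is a morphism between families of algebras in $\cD$, and its derivative is a morphism of $\THH(A)$-bimodules
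\[
Y_0:=\partial\THH(A;B)\longrightarrow tN~.
\]
By Lemmas~\ref{l.DM}(a) and~\ref{l.chain}, this exhibits $tN\simeq\ind\,Y_0$.
Put $Y:=\Sigma Y_0$, and let
\[
\pi\colon tN\longrightarrow Y
\]
be the morphism of bimodules that exhibits $tN\simeq\coind\,Y$.

\begin{lemma}\label{l.N}
The adjoint $N\to rY$ of $\pi$ is an equivalence.
\end{lemma}

\begin{proof}
Motives of $k$-algebras generate $\Mot_k$.
By self-duality~(M1), it suffices to check the claim after applying $\Gamma(UR\ot-)$ for each $k$-algebra $R$.
By the projection formula, the resulting map is the composite
\[
\Gamma(UR\ot N)\longrightarrow\bigl(tUR\ot tN\bigr)^{h\TT}\xrightarrow{~\pi~}tUR\ot Y~,
\]
in which the last two tensor products are formed in $\cD$.
The second arrow is an equivalence because $tUR\ot\coind\,Y\simeq\coind(tUR\ot Y)$.
Since $\Gamma$ and $t$ are continuous, the first arrow is the map
\[
\partial\K(R\ot_kB)\longrightarrow\bigl(\partial\THH(R\ot_kB)\bigr)^{h\TT}
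\]
induced by the Dennis trace.
It is an equivalence by Lemmas~\ref{l.DM}(b) and~\ref{l.chain}.
\end{proof}

\begin{cor}\label{c.galois}
The transformations $tr\simeq\theta tr\to\theta$, for $\theta\in\TT$, assemble to an equivalence between endofunctors of $\cD$:
\[
tr\xrightarrow{~\simeq~}\lim_{\theta\in\TT}\theta~.
\]
\end{cor}

\begin{proof}
For $Y$ as above, the composite $tN\to trY\to\coind\,Y$ is an equivalence, and Lemma~\ref{l.N} shows that its first arrow is one.
So the transformation is an equivalence at $Y$.
The family $M\mapsto k\oplus M$, evaluated at $M=k$, gives $Y=\Sigma\THH(k)$.
This object generates $\cD$, and both functors are continuous.
\end{proof}

\subsection{The first derivative}

Keep the notation of \S\ref{s.galois}, and put
\[
\cC:=\Mod_{UA}(\Mot_k)\qquad\text{and}\qquad\cD_A:=\Mod_{\THH(A)}(\cD)~.
\]
The adjunction $(t,r)$ lifts to these categories, where it is computed on underlying objects.
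So Corollary~\ref{c.galois} also holds on $\cD_A$.
Let $f$ be the endofunctor of $\cC$ given by the bimodule $N$.
Let $g$, $y$, $y_0$ be the endofunctors of $\cD_A$ given by $tN$, $Y$, $Y_0$.
The local system $\theta\mapsto\Tr(y_0\theta)$ on $\TT\simeq\sB\ZZ$ is a spectrum with a $\ZZ$-action, which we denote by $W_0$.

\begin{prop}\label{p.first}
Let $B$ be a family in $\cA$, in either case of Notation~\ref{n.cases}.
\begin{enumerate}
\item
There is an equivalence of $G$-spectra $G_+\wedge_\ZZ W_0\simeq\partial\THHt(B)$, natural in the family.
In particular, the underlying $\TT^2$-spectrum is naturally $\TT^2_+\wedge W_0$.
\item
The trace induces an equivalence
\[
\partial\Kt(B)\xrightarrow{~\simeq~}\bigl(\partial\THHt(B)\bigr)^{hG}~.
\]
\end{enumerate}
\end{prop}

\begin{proof}
In case~(i), take $k=A$.
The quotient of the embedding in Lemma~\ref{l.ff} vanishes at $0\in\cX$.
So Lemma~\ref{l.quot} shows that $\partial\Kt(B/A)\to\partial\Kt(B)$ is an equivalence, and this map is compatible with the traces.
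It therefore suffices to treat case~(ii).

The endofunctor $g$ is $\TT$-invariant.
So taking the trace of $g$ composed with the monodromy defines a local system on $\Map(\TT,\sB\TT)\simeq\sB H$, that is, an $H$-spectrum $W$.
The functor $t$ commutes with the free functors to $\cC\oplus f$ and to $\cD_A\oplus g$.
By Lemma~\ref{l.chain} and the functoriality of traces, we obtain a commutative square of $H$-spectra
\begin{equation}\label{e.square}
\vcenter{\xymatrix{
\Tr(f)\ar[rr]\ar[d]&&W\ar[d]\\
\THH'(\cC,f)\ar[rr]^-{\partial\chi}&&\partial\THHt(B).
}}
\end{equation}
Here $H$ acts trivially on the left column, and the bottom arrow is $G$-equivariant.

The circle of translations along the base is a complement to $H$ in $G$, and it acts on $\THHt$ as the outer Connes operator.
So Lemma~\ref{l.DM}(a), applied to $(\cD_A,g)$, shows that the right vertical map induces an equivalence
\begin{equation}\label{e.indH}
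G_+\wedge_HW\xrightarrow{~\simeq~}\partial\THHt(B)~.
\end{equation}
Use the commutativity of $\TT$ to write $\sB H\simeq\TT\times\sB\TT$.
For each $\theta\in\TT$, the functor $\Tr(-\circ\theta)$ on bimodules is exact and $\TT$-invariant, so it commutes with $\ind$ and $\coind$.
From $tN\simeq\ind\,Y_0$ we get $W\simeq H_+\wedge_\ZZ W_0$, which with~(\ref{e.indH}) proves~(1).
From $tN\simeq\coind\,Y$ we get that $\pi$ induces an equivalence
\begin{equation}\label{e.WH}
W^{hH}\xrightarrow{~\simeq~}\lim_{\theta\in\TT}\Tr(y\theta)~.
\end{equation}

We claim that $\Tr(f)\to W^{hH}$ is an equivalence.
The $\theta$-component of its composite with~(\ref{e.WH}) is induced by the morphism of pairs $(\cC,f)\to(\cD_A,y\theta)$ given by $t$ and
\[
tf\simeq gt\xrightarrow{~\pi~}yt\simeq y\theta t~.
\]
By~(\ref{e.tr}), that composite is
\[
\Tr(f)\longrightarrow\Tr(ryt)~\simeq~\Tr(ytr)\longrightarrow\lim_{\theta\in\TT}\Tr(y\theta)~.
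\]
The transformation $f\to ryt$ is the map $N\ot_{UA}m\to r\bigl(Y\ot_{\THH(A)}tm\bigr)$.
It is an equivalence by Lemma~\ref{l.N} and the projection formula.
The last arrow is an equivalence by Corollary~\ref{c.galois}, since $\Tr(y\circ-)$ preserves finite limits.
This proves the claim.

The subgroup $H$ is normal, and $G/H=\TT$ is a finite complex.
So~(\ref{e.indH}) gives an equivalence of $\TT$-spectra $\TT_+\wedge W^{hH}\simeq\bigl(\partial\THHt(B)\bigr)^{hH}$.
Combine this with Lemma~\ref{l.DM}(a) for $(\cC,f)$, the square~(\ref{e.square}), and the claim.
We find that
\[
\partial\chi\colon\THH'(\cC,f)\longrightarrow\bigl(\partial\THHt(B)\bigr)^{hH}
\]
is an equivalence of $\TT$-spectra.
By Observation~\ref{o.borel} and Lemma~\ref{l.chain}, the map in~(2) is the composite
\[
\K'(\cC,f)\xrightarrow{\rm Dennis}\THH'(\cC,f)^{h\TT}\xrightarrow{~\partial\chi~}\bigl(\partial\THHt(B)\bigr)^{hG}~.
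\]
Its first arrow is an equivalence by Lemma~\ref{l.DM}(b), which completes the proof.
\end{proof}

\begin{observation}\label{o.norm}
For a $G$-spectrum $Z$, there is a natural \bit{norm} $\Sigma Z_{hG}\to Z^{hG}$.
Indeed, the shear is unipotent, so it acts trivially on the adjoint sphere of $\TT^2$.
The norm $\Sigma^2Z_{h\TT^2}\to Z^{h\TT^2}$ is therefore $\ZZ$-equivariant, and we apply $\Sigma^{-1}(-)_{h\ZZ}\simeq(-)^{h\ZZ}$.
The norm is an equivalence if the underlying $\TT^2$-spectrum of $Z$ has the form $\TT^2_+\wedge V$.
So $(-)^{hG}$ preserves the colimit of any diagram whose underlying diagram of $\TT^2$-spectra has this form.
\end{observation}

\subsection{Proof of Theorem~\ref{Y1} and Corollary~\ref{c.stable}}\label{s.Y1}

Let $F$ be a functor from $\cA$ to spectra, and let $\cX:=\cA_{A//A}$ be the category of algebras augmented over $A$.
Write $\Delta_nF$ for the multilinearized $n^{\rm th}$ cross-effect of $F_{|\cX}$.
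Then
\[
D^A_nF(X)~\simeq~\Delta_nF(X,\dots,X)_{h\Sigma_n}\qquad(X\in\cX)~.
\]
Moreover, restriction from $\cA_{/A}$ to $\cX$ is an equivalence between categories of $n$-homogeneous functors (see~\cite{Go} and \S6.1 of~\cite{HA}).

Fix $X_2,\dots,X_n\in\cX$.
For $S\subset\{2,\dots,n\}$, let $A_S$ be the coproduct in $\cX$ of those $X_i$ with $i\in S$, and consider the family
\[
B_S\colon\cX\longrightarrow\cA~,\qquad X_1\longmapsto X_1\amalg_AA_S~.
\]

\begin{observation}\label{o.cross}
Linearizing the $n^{\rm th}$ cross-effect of $F$ in its first variable gives the total fiber of the cube $S\mapsto\partial F(B_S)$.
The functor $\Delta_nF$ is obtained from this by linearizing the other variables, which involves only finite limits and sequential colimits.
\end{observation}

Apply Proposition~\ref{p.first} to the families $B_S$.
Its first part is natural in $X_2,\dots,X_n$ and $S$.
So every $\TT^2$-spectrum that arises from $\THHt$ in Observation~\ref{o.cross} is naturally of the form $\TT^2_+\wedge V$.
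By its second part and Observation~\ref{o.norm}, both maps
\begin{equation}\label{e.multi}
\Delta_n\Kt\xrightarrow{~\rm trace~}\bigl(\Delta_n\THHt\bigr)^{hG}\xleftarrow{~\rm norm~}\Sigma\bigl(\Delta_n\THHt\bigr)_{hG}
\end{equation}
are equivalences.
They are defined without singling out a variable, so they are maps of symmetric multilinear functors.
Taking $\Sigma_n$-coinvariants along the diagonal proves Theorem~\ref{Y1}.

For Corollary~\ref{c.stable}, take the family $M\mapsto A\oplus M$ over $k=A$.
Here $Y_0\simeq\THH(A)\ot_AM$, so $W_0\simeq\THHt(A)\ot_AM$.
Proposition~\ref{p.first} and Observation~\ref{o.norm} identify the derivative of $\Kt$ with
\[
\Sigma(G_+\wedge_\ZZ W_0)_{hG}~\simeq~\Sigma(W_0)_{h\ZZ}~.
\]
For $A=\Sph$ the shear acts trivially on $W_0=M$.
\qed

\subsection{Proof of Theorem~\ref{Y2}}

All algebras in this subsection are connective.

Consider the families $B_S$ of \S\ref{s.Y1}.
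Each preserves pushouts, and the augmentation ideal of $B_S(\Sigma^mX_1)$ is $m$-connective, by Lemma~\ref{l.conn}(2).
So Lemma~\ref{l.conn}(3), with $n=1$, shows that the morphism in $\Cyc_2$
\[
\Omega^m\THHt\bigl(B_S(\Sigma^mX_1),A_S\bigr)\longrightarrow\partial\THHt(B_S)
\]
has $m$-connective fiber.
Proposition~\ref{p.TC}(2) then gives the first of the equivalences
\[
\partial\TCt(B_S)/p\xrightarrow{~\simeq~}\TCt\bigl(\partial\THHt(B_S)\bigr)/p\xrightarrow{~\simeq~}\bigl(\partial\THHt(B_S)\bigr)^{hG}/p~.
\]
The second follows from Propositions~\ref{p.TC}(1) and~\ref{p.first}(1).
By Proposition~\ref{p.first}(2), we conclude that
\[
\trc\colon\partial\Kt(B_S)/p\longrightarrow\partial\TCt(B_S)/p
\]
is an equivalence.
By Observation~\ref{o.cross}, the trace is then an equivalence modulo $p$ on each $\Delta_n$, and hence on each $D_n^A$.
Induction on $n$ proves~(1).

Now suppose that $B\to A$ has $1$-connective fiber.
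By Lemma~\ref{l.conn}(3), the Taylor tower of $\TCt/p$ converges at $B$.
Taking the limit of~(1) over $n$ gives the $p$-adic part of~(2).

For the rational part, write $Z_n:=(P_n^A\THHt)(B,A)\ot\QQ$, and consider the maps
\[
(P_n^A\Kt)(B,A)\ot\QQ\xrightarrow{~\rm trace~}Z_n^{hG}\xleftarrow{~\rm norm~}\Sigma(Z_n)_{hG}~.
\]
These are maps of towers whose layers are homogeneous functors of $B$, so equivalences on layers can be checked on $\cA_{A//A}$.
There, the maps on layers are retracts of the rationalizations of~(\ref{e.multi}).
Indeed, rational $\Sigma_n$-coinvariants are a natural summand, and by Observation~\ref{o.norm} rationalization commutes with the $G$-invariants in~(\ref{e.multi}).
So both maps are equivalences.

By Lemma~\ref{l.conn}(3), the Taylor tower of $\THHt$ converges at $B$, and $D^A_n\THHt(B)$ is $n$-connective.
By Theorem~\ref{Y1}, so is $D_n^A\Kt(B)$.
The limits over $n$ therefore commute with rationalization and with $G$-coinvariants, which finishes the proof.
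\qed

\appendix

\section{Some facts about Taylor towers}

\subsection{Derivatives of algebras and of categories}

We use the following standard form of the chain rule.

\begin{lemma}\label{l.chain}
Let $R$ be a family of associative algebras in a presentably symmetric monoidal stable category $\cV$.
The derivative $\partial R$ of its underlying object is naturally an $R(0)$-bimodule.
If $F$ is a functor from $\Alg(\cV)$ to a presentable stable category that preserves filtered colimits, then, naturally in $F$,
\[
\partial F(R)~\simeq~\colim_m\Omega^mF\bigl(R(0)\oplus\Sigma^m\partial R,\,R(0)\bigr)~.
\]
\end{lemma}

\begin{proof}
The stabilization of algebras augmented over $R(0)$ is the category of bimodules, and $\Omega^\infty$ is the trivial square-zero extension (\S7.3.4 of~\cite{HA}).
Limits and filtered colimits of algebras are computed on underlying objects, so the excisive approximation of $R$ is $R(0)\oplus\partial R$.
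Now apply the chain rule for first derivatives (\S6.2.1 of~\cite{HA}).
\end{proof}

\begin{lemma}\label{l.quot}
Let $Q$ be a functor from $\cX$ to dualizable categories and strongly continuous functors, with $Q(0)=0$.
Then $\partial\K(Q)=0$.
\end{lemma}

\begin{proof}
The pullback $0\times_{Q(\Sigma x)}0$ among dualizable categories is $0$, because a zero functor has a contractible space of automorphisms.
So the map $\K(Q(x))\to\Omega\K(Q(\Sigma x))$ factors through $\K(0)=0$.
Thus every transition map in the colimit defining $\partial\K(Q)$ is null.
\end{proof}

\subsection{Connectivity}

\begin{lemma}\label{l.conn}
Among connective objects of $\cA$, the following hold.
\begin{enumerate}
\item
Consider a strongly coCartesian $m$-cube whose initial edges have $c_i$-connective cofibers, with $c_i\geq1$.
Both the forgetful functor to spectra and $\THHt$ carry it to a cube with $(\sum c_i)$-connective total cofiber.
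\item
If $B\to A$ has $c$-connective fiber, with $c\geq0$, then each $A\amalg_B\cdots\amalg_BA\to A$ has $(c+1)$-connective fiber.
\item
For such $B\to A$, the fiber of $F(B)\to P_n^AF(B)$ is $(n+1)c$-connective for $F=\THHt$, and is $\bigl((n+1)c-4\bigr)$-connective for $F=\TCt/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case~(i) of Notation~\ref{n.cases}, put $k=\Sph$.

By killing homotopy groups, the $i^{\rm th}$ edge is a transfinite composite of attachments of algebra cells of dimension at least $c_i$.
Total cofibers are compatible with composition of cubes and with filtered colimits.
So we may assume that the $i^{\rm th}$ edge attaches a single cell, of dimension $d_i\geq c_i$, to the initial algebra $B$.
Give this cell weight $e_i\in\mathbb N^m$.
The cube becomes a cube of exhaustively filtered algebras, with associated graded
\[
S\longmapsto B\amalg\mathsf{Free}\Bigl(\bigoplus_{i\in S}\Sigma^{d_i}k\Bigr)~.
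\]
The part of weight $w$ is $(\sum w_id_i)$-connective, as one sees by resolving $B$ by free algebras.
The same bound holds after applying $\THHt$, which is built from tensor products and colimits, and so commutes with passing to associated gradeds.
The total cofiber consists of the weights in which every $w_i\geq1$.
This proves~(1).

The algebra in~(2) is obtained from $A$ by attaching cells of dimension at least $c+1$.
So the same filtration proves~(2).

For~(3), recall that $P_nF=\colim_iT_n^iF$, where $T_nF(B)$ is the limit of $F$ over the punctured $(n+1)$-cube of the algebras in~(2).
Put $e=0$ for $F=\THHt$, and $e=4$ for $F=\TCt/p$.
By~(1) and Proposition~\ref{p.TC}(2), the fiber of $F(B)\to T_nF(B)$ is $\bigl((n+1)c-e\bigr)$-connective.
A limit over a punctured $(n+1)$-cube lowers connectivity by at most $n$.
By~(2), the fiber of $T^i_nF(B)\to T_n^{i+1}F(B)$ therefore has connectivity at least
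\[
(n+1)(c+i)-e-ni~\geq~(n+1)c-e~.
\]
Passing to the colimit proves~(3).
\end{proof}

\section{Some facts about isogenies of fibered tori}

\subsection{Cohomological dimension}

\begin{lemma}\label{l.cd}
Let $F\colon\cW^{\sf op}\to\Sp$ take values in $p$-complete, $c$-connective spectra.
Then $\lim F$ is $(c-3)$-connective.
\end{lemma}

\begin{proof}
Let $j\colon\Lat\to\cW$ be the forgetful functor from pointed fibered tori.
Taking $\pi_1$ identifies $\Lat$ with an ordinary category: that of rank $2$ lattices with an oriented flag, and injections of $p$-power index that preserve it.

The left Kan extension along $j$ of the terminal presheaf has value at $E$
\[
\colim_CE/C~\simeq~\sB\bigl(\ZZ[1/p]^2\bigr)~,
\]
where $C$ runs over the finite $p$-subgroups of $E$.
This space has the mod $p$ homology of a point.
Since $F$ is $p$-complete, $\lim F\simeq\lim j^\ast F$.
By the Postnikov tower of $j^\ast F$, it now suffices to show that the constant presheaf $\ZZ$ on $\Lat$ has projective dimension at most $3$.

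For $\Lambda\in\Lat$, let $\mathcal B(\Lambda)$ be the simplicial complex whose $i$-simplices are the chains of lattices in $\Lambda[1/p]$ of the form
\[
\Lambda\subset\Lambda_0\subsetneq\dots\subsetneq\Lambda_i\subset p^{-1}\Lambda_0~.
\]
It is contravariant in $\Lambda$, and has dimension $2$.
Its presheaf of $i$-simplices is a disjoint union of presheaves $\mathsf{Hom}(-,\Lambda_0)/I$.
Here $I\subset\mathsf{Aut}(\Lambda_0)=\ZZ$ is the stabilizer of a chain; it is infinite cyclic and acts freely.
So each presheaf of simplicial $i$-chains has projective dimension at most $1$.
It remains to show that $\mathcal B(\Lambda)$ is contractible.

The order complex of all lattices between $\Lambda$ and $\Lambda[1/p]$ is a cone.
It is obtained from $\mathcal B(\Lambda)$ by adjoining, for each pair $\Lambda_0\subset\Lambda_1$ whose quotient $C$ is not killed by $p$, the chains with these endpoints.
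Adjoin them in order of increasing $|C|$.
Each step attaches the join $\Delta^1\star P$ along $\partial\Delta^1\star P$, where $P$ is the poset of proper nonzero subgroups of $C$.
As in Quillen's~\cite{Qu}, the inclusions $C'\supset C'\cap C[p]\subset C[p]$ contract $P$.
So each step is a homotopy-equivalence, and $\mathcal B(\Lambda)$ is contractible.
\end{proof}

\end{document}
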